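\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mer}{Mer}

\begin{document}

\title[D-algebraic series with coefficients from a finite set]{Differentially Algebraic Power Series with Coefficients from a Finite Set}
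\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if an irrational power series with coefficients from a finite set satisfies an algebraic differential equation, then the number $p(n)$ of distinct blocks of $n$ consecutive coefficients satisfies $p(n)/n\to\infty$. We also prove that the generating function of a morphic sequence of exponential growth is rational or differentially transcendental. Both results extend the theorem of Adamczewski, Dreyfus and Hardouin on automatic sequences.
\end{abstract}

\maketitle

\section{Introduction}\label{SECT:intro}

A power series whose coefficients take only finitely many values is either very simple or very singular. After work of Fatou, P\'olya, Jentzsch and Carlson, this principle was given its definitive form by Szeg\H{o}~\cite{Szego}.

\begin{theorem}[Szeg\H{o}, 1922]\label{THM:szego}
Suppose that the coefficients of $f=\sum a_nz^n$ lie in a finite subset of $\bC$. Then either $(a_n)$ is eventually periodic, so that $f$ is rational, or the unit circle is a natural boundary for $f$.
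\end{theorem}

By the P\'olya--Carlson theorem~\cite{Carlson}, a series with integer coefficients that converges in the unit disc is likewise rational or has the unit circle as a natural boundary.

Solutions of linear differential equations over $\bC(z)$, the \emph{D-finite} functions, have finitely many singularities. A D-finite series with coefficients from a finite set is therefore rational, as van der Poorten and Shparlinski showed in 1996~\cite{PS}. Bell and Chen~\cite{BC} extended this to any number of variables. They then turned to nonlinear equations, and conjectured that the generating function of the nonnegative integer points of a variety is rational as soon as it is differentially algebraic. In one variable, $f$ is \emph{differentially algebraic}, or \emph{D-algebraic}, if $P(z,f,f',\ldots,f^{(r)})=0$ for some nonzero polynomial $P$. Otherwise it is \emph{differentially transcendental}.

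The nonlinear problem is of a different nature, because D-algebraic functions can have natural boundaries. Jacobi's series $\sum z^{n^2}$ is the classical example. (Theta functions also force an exception to the conjecture just mentioned. The parabola $(x-y)^2=x+y$ has generating function $\sum_{m\in\bZ}x^{m(m+1)/2}y^{m(m-1)/2}$, which is Jacobi's theta function of two variables.) The question is thus which sequences over a finite set can be produced by an algebraic differential equation.

Known results rely on large gaps or on a functional equation. The gap theorem of Lipshitz and Rubel~\cite{LR} is of the first kind. Results of the second kind begin with Moore~\cite{Moore} and Mahler~\cite{Mahler}, continue with~\cite{Nishioka,Rande,DHR}, and culminate in the following theorem~\cite{ADH}, which was proved with parametrized difference Galois theory.

\begin{theorem}[Adamczewski, Dreyfus and Hardouin, 2021]\label{THM:adh}
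Let $b\ge2$ be an integer. If $f\in\bC[[z]]$ satisfies a Mahler equation $f(z)=\sum_{i=1}^m c_i(z)f(z^{b^i})$ with $c_i\in\bC(z)$, then $f$ is rational or differentially transcendental.
\end{theorem}

Among sequences over a finite set, Theorem~\ref{THM:adh} covers exactly the automatic ones~\cite{ABS}. The \emph{complexity} of a sequence $(a_n)$ over a finite set is the function
\[p(n):=\#\{a_ja_{j+1}\cdots a_{j+n-1}\mid j\ge0\}\]
that counts its blocks of length $n$. Automatic sequences have $p(n)=O(n)$~\cite{Cobham}. Our main result shows that this bound alone forces the dichotomy, even if it holds only for infinitely many $n$.

\begin{theorem}\label{THM:main}
Let $\Bbbk$ be a field of characteristic zero, and let $(a_n)$ be a sequence in a finite subset $\Delta$ of $\Bbbk$. If $f=\sum a_nz^n$ is D-algebraic, then either $f$ is rational or
\[\lim_{n\to\infty}\frac{p(n)}{n}=\infty.\]
\end{theorem}

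This is the analogue for algebraic differential equations of the theorem of Adamczewski and Bugeaud~\cite{AB} on the digits of algebraic numbers. It applies to all Sturmian sequences and all codings of interval exchange transformations. The method also reaches sequences of quadratic complexity, as in the next theorem. Its terms are defined in Section~\ref{SECT:gf}, and its counterpart for algebraic numbers is in~\cite{ACL}.

\begin{theorem}\label{THM:morphic}
The generating function of a morphic sequence of exponential growth, with values in a field of characteristic zero, is rational or differentially transcendental.
\end{theorem}

The coefficients of $\sum z^{n^2}$ form a morphic sequence of polynomial growth with $p(n)=O(n^2)$. So the growth hypothesis in Theorem~\ref{THM:morphic} cannot be dropped, and $n$ cannot be replaced by $n^2$ in Theorem~\ref{THM:main}. We do not settle the range in between. Both theorems come from a continuation theorem for series with arbitrary coefficients (Theorem~\ref{THM:cont}), which also yields a proof of Theorem~\ref{THM:adh} without Galois theory.

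Section~\ref{SECT:dalg} contains two lemmas on D-algebraic functions. In Section~\ref{SECT:proof} we prove the continuation theorem and deduce Theorem~\ref{THM:main}. Section~\ref{SECT:gf} gives Theorem~\ref{THM:morphic} and further applications.

\section{D-algebraic power series}\label{SECT:dalg}

All fields have characteristic zero. The derivation of a differential field is written $\partial$, or with a prime. We write $F\langle a_1,\ldots,a_m\rangle$ for the differential field generated by $a_1,\ldots,a_m$ over $F$. For $P\in F[Y_0,\ldots,Y_r]$ we abbreviate $P(a,a',\ldots,a^{(r)})$ to $P(a)$. The field of meromorphic functions on a domain $U\subseteq\bC$ is denoted by $\Mer(U)$.

\begin{definition}
An element $a$ of a differential field extension of $F$ is \emph{D-algebraic over $F$} if $F\langle a\rangle$ has finite transcendence degree over $F$. This degree is the \emph{order} of $a$.
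\end{definition}

For $F=\bC(z)$ this agrees with the definition in the introduction. We use the following standard facts.

\begin{prop}[{\cite[Chap.~II]{Kolchin}}]\label{PROP:dalg}
Let $F$ be a differential field.
\begin{itemize}
\item[(i)] If $a_1,\ldots,a_m$ are D-algebraic over $F$, then $F\langle a_1,\ldots,a_m\rangle$ is finitely generated as a field over $F$.
\item[(ii)] If $F_1$ is generated over $F$ by D-algebraic elements, then every element that is D-algebraic over $F_1$ is D-algebraic over $F$.
\item[(iii)] If $a$ has order $r$, then $a,\ldots,a^{(r-1)}$ are algebraically independent over $F$. The relations among $a,\ldots,a^{(r)}$ are the multiples of one irreducible $P\in F[Y_0,\ldots,Y_r]$, and the \emph{separant} $\partial P/\partial Y_r$ does not vanish at $a$.
\end{itemize}
\end{prop}

Our first lemma passes from a sum of products of independent factors to the factors themselves. It uses Johnson's module structure on K\"ahler differentials~\cite{Johnson}.

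\begin{lemma}\label{LEM:factors}
Let $K$ and $M$ be differential subfields of a differential field, linearly disjoint over a common differential subfield $B$. Let $f=\sum_{i=1}^mW_i\Phi_i$, where the $W_i\in K$ are linearly independent over $B$, and so are the $\Phi_i\in M$. If $f$ is D-algebraic over $B$, then all $W_i$ and $\Phi_i$ are D-algebraic over $B$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the $W_i$, and we may assume that $K=B\langle W_1,\ldots,W_m\rangle$. The rule $\partial(a\,db)=a'\,db+a\,db'$ makes $\Omega_{K/B}$ a left module over the ring $K[\partial]$ of linear differential operators, generated by the $dW_i$. We must show that $\dim_K\Omega_{K/B}$ is finite.

The ring $K[\partial]$ is left and right Euclidean. So a finitely generated module is the direct sum of a free module and a module of finite dimension over $K$. It is therefore enough to show that every $K[\partial]$-linear map $\pi\colon\Omega_{K/B}\to K[\partial]$ is zero.

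Put $N=KM$. Linear disjointness gives $\Omega_{N/M}=N\otimes_K\Omega_{K/B}$, so $\pi$ extends to an $N[\partial]$-linear map $\Omega_{N/M}\to N[\partial]$. Since $f$ is D-algebraic, the element $df=\sum\Phi_i\,dW_i$ of $\Omega_{N/M}$ is killed by a nonzero operator. As $N[\partial]$ has no zero divisors, $\sum\Phi_i\,\pi(dW_i)=0$. The $\Phi_i$ are linearly independent over $K$. Comparing coefficients of the powers of $\partial$, we obtain $\pi(dW_i)=0$ for all $i$.
\end{proof}

The second lemma is the analytic part of the argument. Suppose that the general solution of an equation is a combination of finitely many fixed functions, with coefficients that are holomorphic in a large domain. Then the solution has no natural boundary inside that domain. The last step of the proof is a form of Lie's classical reduction of a system with a transitive algebra of symmetries.

\begin{lemma}\label{LEM:continue}
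Let $U\subseteq\bC$ be open and convex, let $U_0\subseteq U$ be an open disc, and let $P\in\bC[z][Y_0,\ldots,Y_r]$ with $r\ge1$. Suppose that
\[y(s,z)=\sum_{i=1}^m w_i(s,z)\,\varphi_i(z),\qquad s\in\bC^r,\ |s|<\epsilon,\]
where the $\varphi_i$ are holomorphic on $U_0$ and the $w_i$ are holomorphic on $\{|s|<\epsilon\}\times U$. Assume that $P(y)=0$ for every $s$. Assume also that, at $s=0$, neither $(\partial P/\partial Y_r)(y)$ nor the Wronskian of $\partial y/\partial s_1,\ldots,\partial y/\partial s_r$ vanishes identically. Then there is $z_1\in U_0$ such that $y(0,z)$ continues analytically along every segment in $U$ that starts at $z_1$, apart from countably many directions.
\end{lemma}

\begin{proof}
Put $\cP=\Mer(U)$ and expand $y=\sum_{\nu\in\bN^r}y_\nu(z)s^\nu$. Every $y_\nu$ lies in $\sum_i\cP\varphi_i$. Hence there is a column vector $\psi$, made of finitely many of the $y_\nu$ and including $y_0$, whose entries span all the $y_\nu$ over $\cP$.

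For $\nu\ne0$, the coefficient of $s^\nu$ in $P(y)=0$ expresses $\sum_j(\partial P/\partial Y_j)(y_0)\,y_\nu^{(j)}$ as a differential polynomial in the $y_\mu$ with $|\mu|<|\nu|$. By induction all $y_\nu$ are D-algebraic over $\bC(z)$. So $F=\cP\langle\psi\rangle\subseteq\Mer(U_0)$ is a finitely generated field extension of $\cP$. Let $u=(u_1,\ldots,u_d)$ be a transcendence basis.

\smallskip\noindent\emph{Step 1: linear symmetries.}
A $\cP$-linear derivation $\delta\colon F\to\Mer(U_0)$ is given by arbitrary values $\delta u_j$. The commutator $\partial\delta-\delta\partial$ is again such a derivation. So $\delta$ commutes with $\partial$ if and only if
\[(\delta u_j)'=\sum_{l=1}^d\frac{\partial u_j'}{\partial u_l}\,\delta u_l\qquad(1\le j\le d).\]
This is a linear system. After shrinking $U_0$ it has a fundamental matrix, and we obtain $\delta_1,\ldots,\delta_d$ commuting with $\partial$, with $\det(\delta_iu_j)\neq0$.

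Apply $\delta_i$ coefficientwise to the identity $P(y)=0$ in $F[[s]]$. We find that $\eta=\sum_\nu(\delta_iy_\nu)s^\nu$ solves
\[\sum_{j=0}^r\frac{\partial P}{\partial Y_j}(y)\,\eta^{(j)}=0\]
in the ring $\Mer(U_0)[[s]]$. The leading coefficient of this equation is a unit, and the $\partial y/\partial s_j$ are $r$ solutions whose Wronskian is a unit. Hence $\eta=\sum_jc_j\,\partial y/\partial s_j$ with $c_j'=0$, that is, with $c_j\in\bC[[s]]$. Thus each $\delta_iy_\nu$ is a finite $\bC$-linear combination of the $y_\mu$, and
\begin{equation}\label{EQ:linear}
\delta_i\psi=A_i\psi
\end{equation}
for some matrices $A_i$ with entries in $\cP$.

In particular $\delta_iF\subseteq F$, and the $\delta_i$ form an $F$-basis of the $\cP$-linear derivations of $F$. Let $\partial_0$ be the derivation of $F$ that agrees with $\partial$ on $\cP$ and kills $u$. Then
\begin{equation}\label{EQ:frozen}
\partial_0=\partial+\sum_{i=1}^d\xi_i\delta_i\qquad\text{with }\xi_i\in F.
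\end{equation}

\smallskip\noindent\emph{Step 2: local coordinates.}
Write $F=\cP(u)(t)$, and let $G\in\cP[u,T]$ be irreducible with $G(u,t)=0$. Let $\cG\subset F$ be the finite set consisting of the entries of $\psi$ and all $u_j'$, $\delta_iu_j$ and $\xi_i$. Write each $g\in\cG$ as $p_g(u,t)/q(u)$, where $p_g$ and $q$ are polynomials over $\cP$. Choose $z_1\in U_0$ at which $u$, $t$, the $A_i$ and the coefficients of $G,p_g,q$ are holomorphic, and at which $q(u)$ and $(\partial G/\partial T)(u,t)$ do not vanish.

Now regard $u_1,\ldots,u_d$ as independent complex variables. By the implicit function theorem, $G=0$ has a holomorphic solution $T$ near $o=(z_1,u(z_1))\in\bC^{1+d}$ with value $t(z_1)$ at $o$. This embeds $F$ in the field of meromorphic germs at $o$. The elements of $\cG$ become holomorphic germs, and our derivations become the holomorphic vector fields
\[\partial_0=\frac{\partial}{\partial z},\qquad \partial=\frac{\partial}{\partial z}+\sum_ju_j'\frac{\partial}{\partial u_j},\qquad \delta_i=\sum_j(\delta_iu_j)\frac{\partial}{\partial u_j}.\]
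The integral curve of $\partial$ through $o$ is the graph of $u(z)$, and on it each $g\in\cG$ restricts to the original function $g(z)$. The integral curve of $\partial_0$ through $o$ is the line $u=u(z_1)$. On it $g$ restricts to a germ $\hat g$ that is algebraic over $\cP$, because $\hat t$ is a root of the nonzero polynomial $G(u(z_1),T)$.

\smallskip\noindent\emph{Step 3: variation of constants.}
Choose coordinates $(z,c_1,\ldots,c_d)$ at $o$ with $\partial c_j=0$ and $c(o)=0$. Since $\delta_iz=0$ and $\partial(\delta_ic_j)=\delta_i(\partial c_j)=0$, each $\delta_i$ is a vector field in the variables $c$ alone. Write the line $u=u(z_1)$ as $x\mapsto(x,c(x))$. By~\eqref{EQ:frozen}, the velocity of $c(x)$ is $\sum_i\hat\xi_i(x)\delta_i$. View $\psi$ as a function of $(z,c)$ and put $H(x,z)=\psi(z,c(x))$. Then~\eqref{EQ:linear} gives
\begin{equation}\label{EQ:lie}
\frac{\partial H}{\partial x}=\Big(\sum_{i=1}^d\hat\xi_i(x)A_i(z)\Big)H.
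\end{equation}
Moreover $H(z_1,z)$ is the original vector $\psi(z)$, and $H(z,z)=\hat\psi(z)$. Let $\Gamma(x,z)$ be the fundamental matrix of~\eqref{EQ:lie} with $\Gamma(z_1,z)=I$. Then
\[\psi(z)=\Gamma(z,z)^{-1}\hat\psi(z).\]

The germs $\hat\psi$, $\hat\xi_i$ and $A_i$ are algebraic over $\Mer(U)$, so their singularities lie over a discrete subset of $U$. Take a segment in $U$ from $z_1$ that meets this subset at most in $z_1$. The germs extend holomorphically to a convex neighbourhood $U'$ of the segment. As~\eqref{EQ:lie} is linear, $\Gamma$ is holomorphic and invertible on $U'\times U'$. Hence $\psi$, and with it $y_0$, extends to $U'$.
\end{proof}

\section{Proof of the main theorem}\label{SECT:proof}

In the linear case the differential equation itself provides the continuation that Szeg\H{o}'s theorem requires. A nonlinear equation does not, and we have no functional equation to which Galois theory could be applied. We use instead the fact that a sequence of low complexity is built, at infinitely many scales, from a bounded number of long blocks. The blocks, their positions and the series $f$ turn out to be pairwise independent. Consequently all solutions near $f$ can be reached by deforming the blocks while the positions stay fixed, and Lemma~\ref{LEM:continue} applies.

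The degree of a rational function is the larger of the degrees of its numerator and denominator in lowest terms. We write $\ord$ for the order at $z=0$.

\begin{definition}\label{DEF:decomp}
Let $L_k\to\infty$ be positive integers. A sequence $(\Phi_k)$ in $\bC[[z]]$ is \emph{sparse} if there is a function $T(D)=e^{o(D)}$ such that $\Phi_k$ has at most $T(D)$ nonzero terms of degree at most $DL_k$, for all $k$ and all $D\ge1$. A series $f\in\bC[[z]]$ is \emph{decomposable} along $(L_k)$ if, for some fixed $m$,
\[f=\sum_{i=1}^mW_{i,k}\,\Phi_{i,k}\qquad\text{for all }k,\]
where the $W_{i,k}\in\bC(z)$ have degree $O(L_k)$ and each sequence $(\Phi_{i,k})_k$ is sparse.
\end{definition}

Sparse sequences are closed under sums, products and differentiation. Hence the series that are decomposable along a given $(L_k)$ form a differential $\bC[z]$-algebra.

\begin{theorem}\label{THM:cont}
Let $f\in\bC[[z]]$ be D-algebraic and decomposable along some sequence. If $f$ is the Taylor series of a function meromorphic in a disc $|z|<\rho$, then this function continues analytically across some point of the circle $|z|=\rho$.
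\end{theorem}

To treat all scales at once, we fix $(L_k)$ and a nonprincipal ultrafilter on the indices $k$. ``Almost all $k$'' means all $k$ in some member of the ultrafilter. Until the end of the proof of Theorem~\ref{THM:cont}, limits in $k$ and the symbols $O(L_k)$ and $o(L_k)$ refer to this ultrafilter.

For a sequence $g=(g_k)$ in $\bC((z))$ put
\[v(g)=\lim_k\frac{\ord g_k}{L_k}\in[-\infty,\infty].\]
Let $\cF$ be the ring of sequences with $v>-\infty$ modulo the ideal of those with $v=\infty$. It is a field with the real valuation $v$, and termwise differentiation makes it a differential field. The constant sequences embed $\bC((z))$ in $\cF$. A \emph{monomial} is the class of a sequence $(c_kz^{n_k})$ with $c_k\in\bC^*$ and $n_k=O(L_k)$. We need three differential subfields of $\cF$:
\begin{itemize}
\item $K$, the classes of sequences of rational functions of degree $O(L_k)$;
\item $M$, the fraction field of the ring $\cS$ of classes of sparse sequences;
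\item $B$, the field generated by the monomials.
\end{itemize}
We have $\bC(z)\subseteq B\subseteq K\cap M$. A nonzero rational function $g$ satisfies $|\ord g|\le\deg g$. Therefore \emph{an identity in $K$ holds termwise for almost all $k$}.

The next three lemmas give the pairwise independence. The first is a function field relative of the lifting and vanishing theorems of Mahler's method~\cite{AF,CZ}, and its proof is a Pad\'e approximation argument of the kind familiar in that subject.

\begin{lemma}\label{LEM:KM}
The fields $K$ and $M$ are linearly disjoint over $B$.
\end{lemma}

\begin{proof}
Let $c_1,\ldots,c_J\in K$ be linearly independent over $B$, and suppose that $\sum c_j\Psi_j=0$ with $\Psi_j\in\cS$. We must show that all $\Psi_j$ vanish. After clearing denominators, the $c_j$ are represented by polynomials of degree at most $hL_k$, where $h$ is any sufficiently large number.

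Let $B_0$ be the field generated by the monomials of valuation zero. Its elements are represented by rational functions of degree $o(L_k)$, so $v$ is trivial on $B_0$. For $\mu\in\bR$ let $B_\mu$ be the $B_0$-line spanned by $(z^{\lfloor\mu L_k\rfloor})$. It contains every monomial of valuation $\mu$, its nonzero elements have valuation $\mu$, and $B_\mu B_{\mu'}=B_{\mu+\mu'}$.

Represent $\Psi_j$ by a sparse sequence. For each $l$, the $l$-th nonzero terms of the members of this sequence (taken to be $0$ when absent) define either zero or a monomial in $\cF$. Thus $\Psi_j$ is a $v$-convergent sum of monomials of nonnegative valuation, at most $e^{o(D)}$ of which have valuation at most $D$. Let $\mu_1,\mu_2,\ldots$ be the positive valuations that occur in $\Psi_1,\ldots,\Psi_J$, and let $\Lambda\ni0$ be the additive monoid they generate. For every $\epsilon>0$,
\[\sum_{\mu\in\Lambda}e^{-\epsilon\mu}\le\prod_i(1-e^{-\epsilon\mu_i})^{-1}<\infty.\]
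So $n(D):=\#(\Lambda\cap[0,D])$ is finite and grows subexponentially. We can therefore choose $D\ge0$ with
\[J\big(n(D+h)-n(D)\big)<n(D).\]

Let $Q$ range over $V=\bigoplus_{\mu\in\Lambda,\,\mu\le D}B_\mu$, which has dimension $n(D)$ over $B_0$. Each $Q\Psi_j$ has an expansion $\sum_{\mu\in\Lambda}b_{j,\mu}$, where $b_{j,\mu}\in B_\mu$ depends $B_0$-linearly on $Q$. By the choice of $D$, some $Q\neq0$ makes $b_{j,\mu}=0$ for all $j$ and all $\mu$ with $D<\mu\le D+h$. Thus there are $G_j\in V$ with
\[v(Q\Psi_j-G_j)>D+h\qquad(1\le j\le J).\]

Since $\sum c_j\Psi_j=0$ and $v(c_j)\ge0$, we get $v(\sum c_jG_j)>D+h$. But $\sum c_jG_j$ is represented by rational functions whose numerators have degree at most $(D+h+o(1))L_k$. Hence $\sum c_jG_j=0$. As $G_j\in B$, all $G_j$ vanish. Therefore $v(\Psi_j)>D+h-v(Q)\ge h$. Since $h$ is arbitrarily large, $\Psi_j=0$.
\end{proof}

\begin{lemma}\label{LEM:EM}
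The fields $\bC((z))$ and $M$ are linearly disjoint over $\bC(z)$.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_J\in\bC((z))$ be linearly independent over $\bC(z)$. Suppose that $\sum g_j\Psi_j=0$, where the $\Psi_j\in\cS$ are not all zero. Choose sparse representatives $(\Psi_{j,k})_k$ and put $n_k=\min_j\ord\Psi_{j,k}$. Then $n_k=O(L_k)$, so the $\Psi_{j,k}$ have boundedly many terms of degree at most $n_k+L_k$. For each of these terms, the exponent minus $n_k$ either is constant for almost all $k$ or tends to infinity. Hence, for almost all $k$,
\[z^{-n_k}\Psi_{j,k}=p_{j,k}+e_{j,k},\]
where the $p_{j,k}$ are polynomials of bounded degree, not all zero, and $\ord e_{j,k}\to\infty$. It follows that $\ord\sum_jp_{j,k}g_j\to\infty$. But these sums are nonzero elements of one finite-dimensional $\bC$-subspace of $\bC((z))$, on which $\ord$ takes finitely many values. This is a contradiction.
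\end{proof}

The third lemma is a weak multiplicity estimate. Related estimates are due to Kolchin~\cite{Kolchin59} and Nesterenko~\cite{Nesterenko}, and the use of the indicial polynomial of the linearized equation is classical (see~\cite{DL}). We need no hypothesis on the equation at $z=0$.

\begin{lemma}\label{LEM:EK}
Let $f\in\bC((z))$ have order $r$ over $\bC(z)$, and let $P$ be its irreducible equation as in Proposition~\ref{PROP:dalg}~(iii). If $Q=(Q_k)\in K[Y_0,\ldots,Y_r]$ satisfies $Q(f)=0$ in $\cF$, then $P$ divides $Q$. In particular, $Q_k(f)=0$ for almost all $k$.
\end{lemma}

\begin{proof}
The polynomial $P$ is irreducible over $K$, since a factorization would hold termwise for almost all $k$. So it suffices to show that $f$ has order $r$ over $K$. Suppose that it has order $s<r$. Let $Q\in K[Y_0,\ldots,Y_s]$ now denote its irreducible equation over $K$, with separant $S$. Then $S(f)\ne0$ in $\cF$, that is, $\ord S_k(f)=O(L_k)$.

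For $j\ge1$ the total derivative $Q^{(j)}$ equals $SY_{s+j}$ plus a polynomial in the earlier variables. So, for some $e$, the polynomial $S^eP$ is congruent modulo $Q',\ldots,Q^{(r-s)}$ to a polynomial in $Y_0,\ldots,Y_s$. The latter vanishes at $f$ and is thus a multiple of $Q$. Hence
\begin{equation}\label{EQ:reduce}
S^eP=\sum_{j=0}^{r-s}A_jQ^{(j)},\qquad A_j\in K[Y_0,\ldots,Y_r],
\end{equation}
and this holds termwise for almost all $k$. Put $\varepsilon_k=Q_k(f)$ and $\cA_k=\sum_jA_{j,k}(f)\,\partial^j$. We have $\ord\varepsilon_k/L_k\to\infty$. For almost all $k$ we have $\varepsilon_k\neq0$, because $s<r$, and $\cA_k\varepsilon_k=0$ by~\eqref{EQ:reduce}.

For a nonzero operator $\cL=\sum b_i\partial^i$ over $\bC((z))$, put $\ord\cL=\min_i(\ord b_i-i)$. Its indicial polynomial $I_{\cL}\ne0$ is defined by $\cL(z^t)=I_{\cL}(t)z^{t+\ord\cL}+\cdots$. We have
\[I_{\cA\cL}(t)=I_{\cA}(t+\ord\cL)\,I_{\cL}(t),\]
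and $I_{\cL}(\ord g)=0$ for every nonzero solution $g\in\bC((z))$ of $\cL g=0$.

Write $\cL_G=\sum_i(\partial G/\partial Y_i)(f)\,\partial^i$ for the linearization at $f$ of a polynomial $G$. Linearizing~\eqref{EQ:reduce} gives
\[S_k(f)^e\,\cL_P=\cA_k\cL_{Q_k}+\sum_j\varepsilon_k^{(j)}\cL_{A_{j,k}}.\]
On the left side $\ord$ is $O(L_k)$, while on the last sum $\ord/L_k$ tends to infinity. So for almost all $k$ the operator $\cA_k\cL_{Q_k}$ is nonzero, and its indicial polynomial is a constant multiple of $I_{\cL_P}$. Since $I_{\cA_k}(\ord\varepsilon_k)=0$, the integer
\[t_k=\ord\varepsilon_k-\ord\cL_{Q_k}\]
is a root of $I_{\cL_P}$. But $\ord\cL_{Q_k}\le\ord S_k(f)=O(L_k)$, so $t_k\to\infty$. This is impossible for the roots of a fixed nonzero polynomial.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{THM:cont}}]
Let $r$ be the order of $f$ over $\bC(z)$, and let $P\in\bC[z][Y_0,\ldots,Y_r]$ be its irreducible equation. If $r=0$, then $f$ is algebraic and the claim is clear. So let $r\ge1$.

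\smallskip\noindent\emph{Step 1: finite-dimensional models.}
Since $f$ is decomposable, we have $f=\sum_{i=1}^mW_i\Phi_i$ in $\cF$ with $W_i\in K$ and $\Phi_i\in M$. Take such an expression with $m$ minimal, so that both families are linearly independent over $B$. By Lemmas~\ref{LEM:factors} and~\ref{LEM:KM}, the $W_i$ and $\Phi_i$ are D-algebraic over $B$. Every monomial $g$ satisfies $(zg'/g)'=0$, so they are D-algebraic over $\bC(z)$ as well. Hence
\[K_1=\bC(z)\langle W_1,\ldots,W_m\rangle,\qquad M_1=\bC(z)\langle\Phi_1,\ldots,\Phi_m\rangle\]
and $K_1M_1$ are finitely generated fields over $\bC$.

Choose finitely generated $\bC$-algebras $R_K$, $R_M$, $R$ with these three fraction fields, such that
\[z,W_i\in R_K,\qquad z,\Phi_i\in R_M,\qquad R_K,R_M\subseteq R.\]
By inverting suitable elements we may assume that all three are smooth and stable under $\partial$. Let $X_K$, $X_M$, $X$ be the corresponding complex affine varieties. On each of them $\partial$ is a vector field with $\partial z=1$, so its integral curves are parametrized by $z$. The projections $\pi_K\colon X\to X_K$ and $\pi_M\colon X\to X_M$ map integral curves to integral curves.

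The elements $f^{(j)}$ lie in $R$. By Lemma~\ref{LEM:EM}, $f,\ldots,f^{(r-1)}$ are algebraically independent over $M_1$. So the morphism
\[\pi=(\pi_M,f,\ldots,f^{(r-1)})\colon X\longrightarrow X_M\times\bC^r\]
is dominant. After inverting one more element of $R$, we may assume that $\pi$ is a submersion and that $(\partial P/\partial Y_r)(f)$ has no zero on $X$.

\smallskip\noindent\emph{Step 2: return to a single scale.}
Let $R_0=R_K[f,\ldots,f^{(r)}]\subseteq R$. There is a nonzero $g\in R_0$ such that every $\bC$-algebra homomorphism $R_0\to\bC$ that does not kill $g$ extends to $R$~\cite[Prop.~5.23]{AM}.

The algebra $R_0$ is finitely presented, and by Lemma~\ref{LEM:EK} each of its relations holds termwise for almost all $k$. So, for almost all $k$, taking $k$-th terms of the generators defines a homomorphism
\[\mathrm{sp}\colon R_0\longrightarrow\bC(z)\langle f\rangle\]
that fixes $z,f,\ldots,f^{(r)}$. For almost all $k$ we also have $\mathrm{sp}(g)\neq0$, and $\mathrm{sp}$ restricts to a homomorphism $R_K\to\bC(z)$ that commutes with $\partial$. Fix such a $k$. The restriction to $R_K$ is an integral curve
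\[\kappa\colon\bC\setminus\Sigma\longrightarrow X_K,\qquad\Sigma\text{ finite}.\]

The images under $\mathrm{sp}$ are meromorphic in $|z|<\rho$. Choose $z_0\notin\Sigma$ in this disc at which the images of the generators of $R_0$ are holomorphic and $\mathrm{sp}(g)$ does not vanish. Evaluation at $z_0$ then extends to a point $x_0\in X$. It satisfies $\pi_K(x_0)=\kappa(z_0)$, and the function $f^{(j)}\in R$ takes the value $f^{(j)}(z_0)$ at $x_0$ for $0\le j\le r$.

\smallskip\noindent\emph{Step 3: deformation.}
Since $\pi$ is a submersion, there is a holomorphic map $s\mapsto x(s)\in X$, defined near $0\in\bC^r$, with $x(0)=x_0$ and
\[\pi(x(s))=\big(\pi_M(x_0),\ f(z_0)+s_1,\ \ldots,\ f^{(r-1)}(z_0)+s_r\big).\]
As $z\in R_M$, the function $z$ has the value $z_0$ at every $x(s)$. Let $x(s,z)$ be the integral curve through $x(s)$, for $z$ in a small disc $U_0$ about $z_0$. Let $y$, $w_i$, $\varphi_i$ be the values of $f,W_i,\Phi_i\in R$ at $x(s,z)$. The curve $\pi_M(x(s,z))$ does not depend on $s$, and so
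\[y(s,z)=\sum_{i=1}^mw_i(s,z)\,\varphi_i(z).\]

We have $P(y)=0$, the separant does not vanish along $y$, and the Wronskian of the $\partial y/\partial s_j$ equals $1$ at $z=z_0$. The solutions $y(0,z)$ and $f(z)$ have the same derivatives of order at most $r$ at $z_0$. As the separant is nonzero there, they coincide.

Choose a bounded convex open set $U\ni z_0$ whose closure avoids $\Sigma$ and which contains points with $|z|>\rho$. Shrink $U_0$ so that it lies in $U$ and in the disc $|z|<\rho$. The integral curve $\pi_K(x(0,z))=\kappa(z)$ exists on a neighbourhood of $\overline U$. By holomorphic dependence on initial conditions, $\pi_K(x(s,z))$ extends holomorphically to $\{|s|<\epsilon\}\times U$ for some $\epsilon>0$. Hence so do the $w_i$. By Lemma~\ref{LEM:continue}, $f$ continues analytically along a segment from a point of $U_0$ to a point with $|z|>\rho$.
\end{proof}

It remains to link complexity with decomposability. We cut the sequence at its right special blocks, as is usual in the study of Rauzy graphs~\cite{CN}.

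\begin{lemma}\label{LEM:blocks}
Let $(a_n)$ be a sequence in a finite set $\Delta\subset\bC$. Suppose that $L_k\to\infty$ and that, for some constant $C$,
\begin{equation}\label{EQ:scales}
p(L_k)\le CL_k\quad\text{and}\quad p(L_k+1)-p(L_k)\le C\qquad\text{for all }k.
\end{equation}
Then $f=\sum a_nz^n$ is decomposable along $(L_k)$.
\end{lemma}

\begin{proof}
Rational series are decomposable, so we assume that $(a_n)$ is not eventually periodic. Put $L=L_k$ and $b_j=a_j\cdots a_{j+L-1}$. Call a block of length $L$ \emph{marked} if it equals $b_0$ or has at least two extensions on the right to a block of length $L+1$. There are at most $C+1$ marked blocks. Call a position $j$ marked if $b_j$ is marked.

If $j$ is unmarked, then $b_j$ determines $b_{j+1}$. A run of $p(L)+1$ unmarked positions would contain two equal blocks, and the sequence would be eventually periodic. So there are infinitely many marked positions, and consecutive ones $j<j'$ satisfy $j'-j\le p(L)+1$. The word $e=a_j\cdots a_{j+L}$ determines $b_j,b_{j+1},\ldots,b_{j'}$ in turn, and hence it determines the word $a_j\cdots a_{j'-1}$. Therefore
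\[f=\sum_eV_e\Theta_e,\qquad\Theta_e=\sum_{j:\ a_j\cdots a_{j+L}=e}z^j.\]
Here $e$ runs over the at most $(C+1)|\Delta|$ blocks of length $L+1$ that extend a marked block on the right, and $V_e$ is a polynomial of degree at most $CL$.

Let $q\le L+1$ be the least period of the word $e$. Suppose that $e$ occurs at two positions $j<j'$ in one of the intervals $I_l=[lL/2,(l+1)L/2)$. Then $j'-j<L/2$ is a period of $e$, and $q\le j'-j$. By the theorem of Fine and Wilf~\cite{FW}, a word that has two periods whose sum is at most its length also has their greatest common divisor as a period. Hence $q$ divides $j'-j$. The two occurrences overlap in at least $q$ letters, so $a_j\cdots a_{j'+L}$ has period $q$, and $e$ occurs at each of $j,j+q,\ldots,j'$.

Thus the occurrences of $e$ in $I_l$ form an arithmetic progression with difference $q$. They contribute at most two terms to $(1-z^q)\Theta_e$, both of degree at least $lL/2$. So $(1-z^q)\Theta_e$ has at most $4D+2$ terms of degree at most $DL$. Finally, $V_e/(1-z^q)$ has degree $O(L)$.
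\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{THM:main}}]
The field generated by $\Delta$ and the coefficients of an equation for $f$ embeds in $\bC$, so we may take $\Bbbk=\bC$. Suppose that $p(n)/n$ does not tend to infinity. As $p$ is nondecreasing, there is a constant $C$ with $p(2n)\le Cn$ for infinitely many $n$. For each such $n$, some $L\in[n,2n)$ satisfies $p(L+1)-p(L)\le C$, and also $p(L)\le CL$. So~\eqref{EQ:scales} holds for a sequence $L_k\to\infty$, and $f$ is decomposable by Lemma~\ref{LEM:blocks}. By Theorem~\ref{THM:cont}, the unit circle is not a natural boundary for $f$. By Theorem~\ref{THM:szego}, $(a_n)$ is eventually periodic and $f$ is rational.
\end{proof}

\section{Generating functions of words and partitions}\label{SECT:gf}

We begin with sequences that come from dynamics.

\begin{cor}\label{COR:iet}
Let $T$ be an interval exchange transformation of $[0,1)$, and let $\chi\colon[0,1)\to\bC$ be a right-continuous step function with finitely many steps. For every $x\in[0,1)$, the series $\sum\chi(T^nx)z^n$ is rational or differentially transcendental. In particular, the Hecke--Mahler series
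\[\sum_{n\ge0}\lfloor n\alpha+\beta\rfloor z^n\]
is differentially transcendental for every irrational real $\alpha$ and every real $\beta$.
\end{cor}

\begin{proof}
Cut $[0,1)$ into $d$ half-open intervals on each of which $T$ is a translation and $\chi$ is constant. The preimages of the cut points under $T^0,\ldots,T^{n-1}$ divide $[0,1)$ into at most $(d-1)n+1$ intervals. On each of them $\chi,\chi\circ T,\ldots,\chi\circ T^{n-1}$ are constant. So $p(n)\le(d-1)n+1$, and Theorem~\ref{THM:main} applies. The first differences of $\lfloor n\alpha+\beta\rfloor$ form such a sequence for the rotation by $\alpha$. They are integers with irrational mean, so they are not eventually periodic.
\end{proof}

For quadratic $\alpha$ and $\beta=0$ the last statement is known from Mahler's method in two variables; see~\cite{Nishioka}.

A sum of sequences of linear complexity need not have linear complexity. The dichotomy nevertheless survives sums, products and differentiation.

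\begin{theorem}\label{THM:algebra}
Let $f_1,\ldots,f_m\in\bC[[z]]$ have coefficients from a finite set, each with complexity $O(n)$. Then every polynomial over $\bC(z)$ in the $f_i$ and their derivatives is rational or differentially transcendental.
\end{theorem}

\begin{proof}
Replacing each sequence by the indicator sequences of its values, we may assume that all coefficients are $0$ or $1$. Apply the choice of scales in the proof of Theorem~\ref{THM:main} to the sum of the complexities. This gives one sequence $(L_k)$ that satisfies~\eqref{EQ:scales} for all the $f_i$. So every element of the differential ring $\cR$ generated by the $f_i$ over $\bQ[z]$ is decomposable.

Let $g$ be a D-algebraic polynomial expression as in the statement. After clearing denominators, $g=\sum\omega_jg_j$ with $\omega_j\in\bC$ and $g_j\in\cR$. In a shortest such expression both families are linearly independent over $\bQ$. The fields $\bC$ and $\bQ((z))$ are linearly disjoint over $\bQ$, and $g$ is D-algebraic over $\bQ$ by Proposition~\ref{PROP:dalg}~(ii). By Lemma~\ref{LEM:factors}, each $g_j$ is D-algebraic. A nonzero multiple of $g_j$ has integer coefficients and converges in the unit disc. So $g_j$ is rational by Theorem~\ref{THM:cont} and the P\'olya--Carlson theorem.
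\end{proof}

We turn to morphic sequences. Let $\sigma$ be an endomorphism of the free monoid on a finite alphabet. Let $b$ be a letter such that $\sigma(b)$ begins with $b$ and the lengths $\ell_k=|\sigma^k(b)|$ tend to infinity. The words $\sigma^k(b)$ converge to an infinite word $u_0u_1\cdots$ fixed by $\sigma$. A sequence is \emph{morphic} if it has the form $a_n=\tau(u_n)$ for some map $\tau$ on the alphabet. By a theorem of Salomaa and Soittola (see~\cite{CN}), we have $\ell_k\asymp k^e\lambda^k$ for an integer $e\ge0$ and a real number $\lambda\ge1$. The sequence has \emph{exponential growth} if it can be obtained in this way with $\lambda>1$. This includes all automatic sequences and all fixed points of primitive substitutions.

\begin{proof}[{\bf Proof of Theorem~\ref{THM:morphic}}]
Suppose that $f=\sum a_nz^n$ is D-algebraic. As before we may work over $\bC$. We may also assume that every letter occurs in $\sigma^h(b)$ for some fixed $h$. Put $L_k=\ell_k$. For a letter $c$, let $W_{c,k}$ be the polynomial whose coefficients spell the word $\tau(\sigma^k(c))$. Its degree is at most $\ell_{k+h}=O(L_k)$. Since $u_0u_1\cdots$ is fixed by $\sigma^k$,
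\[f=\sum_cW_{c,k}\Phi_{c,k},\qquad\Phi_{c,k}=\sum_{i:\ u_i=c}z^{|\sigma^k(u_0\cdots u_{i-1})|}.\]

There is $\gamma>0$ such that $\ell_{k+j}\ge\gamma\lambda^j\ell_k$ for all $k\ge1$ and $j\ge0$. Given $D\ge1$, let $j$ be least with $\gamma\lambda^j>D$. For $i\ge\ell_j$, the exponent $|\sigma^k(u_0\cdots u_{i-1})|$ is at least $\ell_{k+j}>DL_k$. So $\Phi_{c,k}$ has at most $\ell_j\le(2D)^{O(1)}$ terms of degree at most $DL_k$. Hence $f$ is decomposable, and it is rational by Theorems~\ref{THM:cont} and~\ref{THM:szego}.
\end{proof}

\begin{example}
The morphism $0\mapsto001$, $1\mapsto1$ has $\lambda=2$. Its fixed point $0010011\cdots$ has complexity of order $n^2$~\cite{Pansiot}, so Theorem~\ref{THM:main} does not apply to it. By Theorem~\ref{THM:morphic}, its generating function is differentially transcendental.
\end{example}

Theorem~\ref{THM:cont} places no restriction on the values of the coefficients. We give two applications in which they may be unbounded.

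\begin{proof}[{\bf A new proof of Theorem~\ref{THM:adh}}]
Iterating the Mahler equation gives
\[f(z)=\sum_{i=1}^mW_{i,k}(z)\,f(z^{b^{k+i}}).\]
The $W_{i,k}$ are entries of $A(z)A(z^b)\cdots A(z^{b^k})$, where $A$ is the companion matrix of the equation, so they have degree $O(b^k)$. Thus $f$ is decomposable along $L_k=b^k$. By Rand\'e's theorem~\cite{Rande,BCR}, $f$ is meromorphic in the unit disc, and it is rational unless the unit circle is a natural boundary. Theorem~\ref{THM:cont} completes the proof.
\end{proof}

\begin{theorem}\label{THM:product}
Let $(n_j)$ be positive integers with $n_{j+1}\ge\lambda n_j$ for some $\lambda>1$, and let $(e_j)$ be a bounded sequence of integers. Then $\prod_j(1-z^{n_j})^{e_j}$ is rational or differentially transcendental.
\end{theorem}

\begin{proof}
Put $L_k=n_k$. The product over $j<k$ is a rational function of degree $O(L_k)$. In the product over $j\ge k$, every exponent up to $DL_k$ has the form $\sum m_jn_j$, where $0\le m_j\le D$ and $k\le j\le k+\log_\lambda D$. There are at most $(D+1)^{1+\log_\lambda D}=e^{o(D)}$ such exponents. So the full product is decomposable. It has integer coefficients and converges in the unit disc, and we conclude by Theorem~\ref{THM:cont} and the P\'olya--Carlson theorem.
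\end{proof}

\begin{example}
The generating function of the partitions into Fibonacci numbers $1,2,3,5,\ldots$ grows faster than every power of $1/(1-z)$ as $z\to1^-$. It is therefore not rational, and so it is differentially transcendental.
\end{example}

\begin{example}\label{EX:theta}
Let $\sigma$ be given by $b\mapsto bcdd$, $c\mapsto cdd$, $d\mapsto d$, and let $\tau(b)=\tau(c)=1$ and $\tau(d)=0$. Then $\ell_k=(k+1)^2$, and the generating function is the D-algebraic series $\sum z^{n^2}$. A block of length $n$ that contains two ones must start before position $n^2$, and there are at most $n+1$ other blocks. So $p(n)=O(n^2)$.
\end{example}

We know of no irrational D-algebraic series whose complexity has smaller order than in Example~\ref{EX:theta}, and we expect that theta series mark the true threshold.

\begin{conjecture}
A D-algebraic power series with coefficients from a finite subset of a field of characteristic zero is rational if $p(n)=o(n^2)$.
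\end{conjecture}

\end{document}
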